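\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rc}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Non-commutative $H^\infty$]{Cotype, Grothendieck's inequality and
weak compactness for non-commutative $H^\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\A$ be a maximal subdiagonal subalgebra of a $\sigma$-finite von
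Neumann algebra, a nest algebra, or the algebra of analytic elements of a
flow. We prove that the dual of $\A$ has cotype $2$, that bounded bilinear
forms on $\A$ satisfy the non-commutative Grothendieck inequality, and that
$\A$ has Pe\l czy\'nski's property (V). These results extend Bourgain's
theorems on $H^\infty$ to the non-commutative setting. In particular, the
non-commutative spaces $L^1/H^1$, including the quotient of the trace class
by the triangular matrices, have cotype $2$. As an application, every closed
subspace of $\A^*$ either is superreflexive or contains a complemented copy
of $\ell^1$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{B1,B2}, Bourgain proved that $L^1/H^1$ has cotype $2$ and that
Grothendieck's theorem holds for $H^\infty$: every bounded bilinear form on
$H^\infty$ extends to $L^\infty$. In \cite{B3}, he proved that $H^\infty$
has Pe\l czy\'nski's property (V), that is, every operator on $H^\infty$
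which is not weakly compact is an isomorphism on a copy of $c_0$. Other
approaches to the results of \cite{B1} were later found by Kislyakov
\cite{K} and Pisier \cite{P4}.

For self-adjoint algebras of operators, the corresponding facts are well
known. The dual of a $C^*$-algebra has cotype $2$ by a theorem of
Tomczak-Jaegermann \cite{TJ}, and Rademacher averages in it were computed by
Lust-Piquard and Pisier \cite{LP}. Grothendieck's inequality for
$C^*$-algebras is due to Pisier \cite{P1} and Haagerup \cite{H}, and
property (V) to Pfitzner \cite{Pf}. In the same circle of ideas,
Randrianantoanina \cite{R2} extended the Kadec--Pe\l czy\'nski decomposition
to non-commutative symmetric spaces and derived a dichotomy for subspaces of
$L^p(\M,\tau)$. Arguments of this kind rely on the functional calculus,
typically to cut an operator into an equi-integrable part and a part with
small support. Such cuts destroy analyticity.

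The natural common setting for the two theories is that of Arveson's
subdiagonal algebras \cite{Ar}, whose basic examples are $H^\infty$ and the
algebra of upper triangular operators on $\ell^2$. Riesz projections and
interpolation are available there \cite{MW,R1,P3,PX}, and Ueda \cite{U}
proved that the predual of a finite subdiagonal algebra is weakly
sequentially complete. Whether the non-commutative $L^1/H^1$ has cotype $2$
is a problem recorded by Pisier and Xu \cite[Section~8]{PX}. As far as we
know, even finite cotype had not been established for triangular matrices.

In this paper we solve that problem and extend all three of Bourgain's
theorems. Let $\A\subset\M$ be a maximal subdiagonal subalgebra of a
$\sigma$-finite von Neumann algebra, a nest subalgebra of any von Neumann
algebra, or the algebra of analytic elements of a flow. We show in
Theorem~\ref{main} that $\A^*$ satisfies the non-commutative Khintchine
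inequality and has cotype $2$, that every bounded bilinear form on $\A$
extends to $\M$, and that $\A$ has property (V). The constants are absolute,
and no trace or approximation property is assumed. As applications, we find
that $\A$ is a Grothendieck space, and we obtain a Kadec--Pe\l czy\'nski
dichotomy for subspaces of $\A^*$ and the operator space form of
Grothendieck's inequality for $\A$.

Everything is deduced from one substitute for spectral projections. If
positive contractions $h_i\in\M$ have an average of small norm, then there
are sectorial elements $\alpha_i\in\A$ with $\re\alpha_i\geq h_i$ whose real
parts again have an average of small norm. The resolvents
$(1+\alpha_i)^{-1}$ belong to $\A$ and can be used to cut on both sides.
Analytic cut-off functions are central to the commutative proofs
\cite{B1,B3,K}. Our construction combines the iteration of Rubio de Francia
\cite{RdF} with the device, used by Pisier in \cite{P3}, of factoring an
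analytic element before applying the Riesz projection. The link between
weights and sectorial functions goes back to the Helson--Szeg\H o theorem
(see \cite{LX} for subdiagonal algebras).

Our references are \cite{T} for von Neumann algebras, \cite{PX} for
non-commutative $L^p$ and $H^p$-spaces, and \cite{D} for Banach spaces.

\section{Definitions and preliminary results}

Throughout, $\M$ is a von Neumann algebra and $\A$ is a weak$^*$ closed
subalgebra containing the identity. The symbol $\A^*$ always denotes the
Banach space dual, and we put $\A^\sharp=\{a^*:a\in\A\}$.

Let $\cE$ be a faithful normal conditional expectation from $\M$ onto
$\D=\A\cap\A^\sharp$. The algebra $\A$ is \emph{subdiagonal} with respect
to $\cE$ if $\cE$ is multiplicative on $\A$ and $\A+\A^\sharp$ is weak$^*$
dense in $\M$. It is \emph{maximal} if no larger algebra is subdiagonal
with respect to $\cE$. It is \emph{semi-finite} if $\tau\circ\cE=\tau$ for
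a faithful normal trace $\tau$ which is semi-finite on $\D$, and
\emph{finite} if moreover $\tau(1)=1$. We write $\A_0=\A\cap\ker\cE$.

Finite subdiagonal algebras are maximal \cite{Ex}, and they have the
following properties. The first two are from \cite{Ar} and the third from
\cite{MW,R1}; see also \cite[Section~8]{PX}.
\begin{itemize}
\item[(F1)] $\A=\{x\in\M:\tau(xa)=0\text{ for all }a\in\A_0\}$.
\item[(F2)] Every positive invertible element of $\M$ is of the form $b^*b$
with $b,b^{-1}\in\A$.
\item[(F3)] The orthogonal projection $\cR$ of $L^2(\M,\tau)$ onto the
closure of $\A^\sharp$ vanishes on $\A_0$, and its norm on $L^4(\M,\tau)$
is at most an absolute constant $c\geq1$.
\end{itemize}

\begin{definition}\label{analytic}
We call $\A\subset\M$ an \textbf{analytic algebra} if it is one of the
following:
\begin{itemize}
\item[(a)] a semi-finite subdiagonal algebra;
\item[(b)] a maximal subdiagonal algebra, with $\M$ $\sigma$-finite;
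\item[(c)] a nest subalgebra
$\{x\in\M:(1-p)xp=0\text{ for all }p\in\mathcal P\}$, where $\mathcal P$ is
a totally ordered set of projections in $\M$;
\item[(d)] the algebra $H^\infty(\sigma)$ of a weak$^*$ continuous
one-parameter automorphism group $\sigma$ of $\M$. It consists of those $x$
for which $t\mapsto\psi(\sigma_t(x))$ is in $H^\infty(\mathbb R)$ for every
$\psi\in\M_*$.
\end{itemize}
\end{definition}

Each of these classes is stable under passing to $M_m(\A)\subset M_m(\M)$.

All probability spaces $\Omega$ below are finite, and their points have
positive mass. A \emph{random element} of $\M$ is a function
$z:\Omega\to\M$, and $\E z$ is its mean. Relations between random elements
are understood pointwise. We set
\[
\rc z=\max\{\|\E z^*z\|,\|\E zz^*\|\}^{1/2}.
\]
This is a norm, and $\|\E yz\|\leq\rc y\,\rc z$ by the Cauchy--Schwarz
inequality. We denote independent symmetric signs by $\eps_i$. For a finite
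sequence $(x_i)$ in $\M$, let
\[
\|(x_i)\|_{RC}=\rc{\textstyle\sum\eps_ix_i}
=\max\Big\{\Big\|\sum x_i^*x_i\Big\|,\Big\|\sum x_ix_i^*\Big\|\Big\}^{1/2}.
\]
Bessel's inequality gives
\begin{equation}\label{bessel}
\|(\E\,\eps_iz)_i\|_{RC}\leq\rc z.
\end{equation}
The cotype $2$ constant $C_2(Y)$ of a Banach space $Y$ is the least $C$ such
that $\sum\|y_i\|^2\leq C^2\,\E\|\sum\eps_iy_i\|^2$ for all finite sequences
in $Y$.

We use the minimax principle in the following form. If every member of a
convex cone of continuous affine real functions on a compact convex set has
a non-negative maximum, then all the members are non-negative at some common
point.

The next notion is the main tool of the paper.

\begin{definition}\label{majorants}
Let $K\geq1$. We say that $\A$ \textbf{has $K$-majorants} in $\M$ if, for
every random element $h$ of $\M$ with $0\leq h\leq1$, there is a random
element $\alpha$ of $\A$, on the same probability space, such that:
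\begin{itemize}
\item[(M1)] $\re\alpha\geq h$;
\item[(M2)] $-K\re\alpha\leq\im\alpha\leq K\re\alpha$;
\item[(M3)] $\|\E\re\alpha\|\leq K\|\E h\|^{1/4}$.
\end{itemize}
\end{definition}

These conditions are convex in $\alpha$, which makes them easy to transfer.

\begin{lemma}\label{permanence}
\begin{itemize}
\item[(i)] The intersection of a decreasing net of algebras with
$K$-majorants in $\M$ has $K$-majorants.
\item[(ii)] Let $e_i\in\A$ be projections increasing to $1$. If each
$e_i\A e_i$ has $K$-majorants in $e_i\M e_i$, then $\A$ has $K$-majorants
in $\M$.
\item[(iii)] Suppose that $\A$ has $K$-majorants in $\M$ and is invariant
under an abelian group $\Gamma$ of $*$-automorphisms of $\M$. Then
$\A\cap\M^\Gamma$ has $K$-majorants in the fixed point algebra $\M^\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $h$. Conditions (M1)--(M3) imply that
$\|\alpha(\omega)\|\leq K(1+K)/\mathbb P(\omega)$. Hence their solutions in
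a weak$^*$ closed algebra form a weak$^*$ compact convex set. Now (i)
follows from compactness and (iii) from the Markov--Kakutani theorem. For
(ii), take a weak$^*$ cluster point of solutions for $e_ihe_i$.
\end{proof}

In the rest of this section, we assume that $\A$ has $K$-majorants in $\M$.
The letter $C$ denotes constants depending only on $K$.

\begin{lemma}\label{resolvent}
Let $\alpha\in\A$ satisfy {\rm(M2)}, and put $W=\re\alpha\geq0$. Then
$\Psi=(1+\alpha)^{-1}$ belongs to $\A$, both $\Psi$ and $1-\Psi$ are
contractions, and
\begin{gather}
\Psi^*(1+2W)\Psi\leq1,\qquad \Psi^*\Psi\leq(1+2W)^{-1},\label{res1}\\
(1-\Psi)^*(1+W)(1-\Psi)\leq(1+K)^2W.\label{res2}
\end{gather}
The same inequalities hold with $\Psi^*$ in place of $\Psi$.
\end{lemma}

\begin{proof}
The spectrum of $\alpha$ lies in the closed right half-plane. Thus $-1$ is
in the unbounded component of the resolvent set, and $\Psi\in\A$. From
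\[
(1+\alpha)^*(1+\alpha)=1+2W+\alpha^*\alpha
\]
we get $\Psi^*(1+2W)\Psi+(1-\Psi)^*(1-\Psi)=1$. Inverting
$(1+\alpha)(1+\alpha)^*\geq1+2W$ gives the second inequality of
\eqref{res1}.

Let $\xi$ be a vector and $\zeta=(1-\Psi)\xi$, so that
$(1+\alpha)\zeta=\alpha\xi$. By (M2),
\[
\langle(1+W)\zeta,\zeta\rangle=\re\langle\alpha\xi,\zeta\rangle
\leq(1+K)\|W^{1/2}\xi\|\,\|W^{1/2}\zeta\|.
\]
Since $\|W^{1/2}\zeta\|^2\leq\langle(1+W)\zeta,\zeta\rangle$, this proves
\eqref{res2}. The same computations apply to $\alpha^*$.
\end{proof}

The first consequence allows us to make any contraction disjoint from a
given small one without leaving $\A$.

\begin{proposition}\label{disjoint}
For every random contraction $z$ in $\M$, there is a random contraction
$\Psi$ in $\A$ such that $\rc{1-\Psi}\leq C\rc z^{1/8}$ and
\begin{equation}\label{disj}
\|\Psi x\Psi+\tfrac13\lambda z\|\leq1
\qquad(x\in\M,\ \|x\|\leq1,\ \lambda\in\mathbb C,\ |\lambda|\leq1).
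\end{equation}
\end{proposition}

\begin{proof}
Let $h=(|z|+|z^*|)/2$. Since $(\E|z|)^2\leq\E|z|^2$, and likewise for $z^*$,
we have $\|\E h\|\leq\rc z$. Take $\alpha$ from Definition~\ref{majorants}
and put $\Psi=(1+\alpha)^{-1}$. The estimate of $\rc{1-\Psi}$ follows from
\eqref{res2} and (M3). As $(1+2W)^{-1}\leq(1+2h)^{-1}\leq1-\frac23h$,
Lemma~\ref{resolvent} gives
\[
\Psi^*\Psi+\tfrac13|z|\leq1,\qquad \Psi\Psi^*+\tfrac13|z^*|\leq1.
\]
For unit vectors $\xi,\eta$, the Cauchy--Schwarz inequality now yields
\[
|\langle(\Psi x\Psi+\tfrac13\lambda z)\xi,\eta\rangle|
\leq\|\Psi\xi\|\,\|\Psi^*\eta\|
+\tfrac13\big\||z|^{1/2}\xi\big\|\,\big\||z^*|^{1/2}\eta\big\|\leq1.
\qedhere
\]
\end{proof}

The second consequence is a truncation of Rademacher sums. It uses a
standard moment estimate, whose proof we include.

\begin{lemma}\label{moments}
If $G=\sum\eps_ix_i$ and $\|(x_i)\|_{RC}\leq1$, then
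$\|\E\exp(|G|^2/8)\|\leq2$.
\end{lemma}

\begin{proof}
Let $\M$ act on $H$, and let $H_k\subset L^2(\Omega;H)$ be the space of
Walsh polynomials of degree at most $k$. Let $\partial_i$ remove the factor
$\eps_i$ from the Walsh monomials containing it and annihilate the others.
Multiplication by $\eps_i$ is $\partial_i+\partial_i^*$, and
$\sum\|\partial_i\eta\|^2\leq k\|\eta\|^2$ for $\eta\in H_k$. Hence
$\sum x_i\partial_i$ and $\sum x_i^*\partial_i$ map $H_k$ to $H_{k-1}$ with
norm at most $\sqrt k$. Taking adjoints, we see that $G$ and $G^*$ map
$H_{k-1}$ to $H_k$ with norm at most $2\sqrt k$. Applying $m$ alternating
factors $G,G^*,G,\dots$ to a vector in $H_0=H$ gives
$\|\E|G|^{2m}\|\leq4^mm!$. It remains to sum the exponential series.
\end{proof}

\begin{proposition}\label{truncation}
Let $G=\sum\eps_ix_i$, where $x_i\in\A$ and $\|(x_i)\|_{RC}\leq1$. There
are random elements $F_n$ of $\A$, $n\geq1$, such that $F_n=G$ for all large
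$n$, and
\[
\|F_n\|\leq2\sqrt n,\qquad \rc{G-F_n}\leq C\sqrt n\,e^{-n/64}.
\]
\end{proposition}

\begin{proof}
Let $\chi_j(t)=\min\{(t-j)_+,1\}$. Then $\chi_j(t)\leq e^{(t-j)/8}$ and
$\sum_{j\geq n}\chi_j(t)=(t-n)_+$. By Lemma~\ref{moments}, the random
positive contractions $\chi_j(|G|^2)$ and $\chi_j(|G^*|^2)$ have means of
norm at most $2e^{-j/8}$. They vanish for large $j$. Choose a majorant for
each non-zero one with $j\geq n$, and let $\alpha$ be the sum of these
majorants. Then $\alpha$ satisfies (M2), and $W=\re\alpha$ satisfies
\[
G^*G\leq n+W,\qquad GG^*\leq n+W,\qquad \|\E W\|\leq Ce^{-n/32}.
\]
With $\Psi=(1+\alpha)^{-1}$, define
\[
F_n=G-(1-\Psi)G(1-\Psi)=\Psi G+(1-\Psi)G\Psi.
\]
By \eqref{res1} and its adjoint version, $\|G\Psi\|$ and $\|\Psi G\|$ are at
most $\sqrt n$. Thus $\|F_n\|\leq2\sqrt n$. Since $1-\Psi$ is a
contraction, \eqref{res2} gives
\[
|G-F_n|^2\leq(1-\Psi)^*(n+W)(1-\Psi)\leq n(1+K)^2W.
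\]
The same bound holds for $|(G-F_n)^*|^2$, and we take means. For large $n$
we have $\alpha=0$, so $F_n=G$.
\end{proof}

\section{Bourgain's theorems for analytic algebras}

We can now state our main result. States on $\M$ are not assumed to be
normal.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following hold for all
analytic algebras $\A\subset\M$ and $\B\subset\N$.
\begin{itemize}
\item[(i)] For a finite sequence $\phi=(\phi_i)$ in $\A^*$, put
\[
[\phi]=\sup\Big\{\Big|\sum\phi_i(x_i)\Big|:
x_i\in\A,\ \|(x_i)\|_{RC}\leq1\Big\}.
\]
Then $\E\|\sum\eps_i\phi_i\|\leq[\phi]\leq C\,\E\|\sum\eps_i\phi_i\|$.
In particular, $\A^*$ has cotype $2$ with constant at most $C$.
\item[(ii)] If $Y$ has cotype $2$ and $u:\A\to Y$ is bounded, there arestates $f_1,f_2$ on $\M$ such that
\[
\|ux\|\leq C\,C_2(Y)^2\|u\|\big(f_1(xx^*)+f_2(x^*x)\big)^{1/2}
\qquad(x\in\A).
\]
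In particular, $u$ factors through a Hilbert space and extends to $\M$.
\item[(iii)] If $V$ is a bounded bilinear form on $\A\times\B$, there are
states $f_1,f_2$ on $\M$ and $g_1,g_2$ on $\N$ such that
\[
|V(x,y)|\leq C\|V\|\big(f_1(xx^*)+f_2(x^*x)\big)^{1/2}
\big(g_1(y^*y)+g_2(yy^*)\big)^{1/2}.
\]
Moreover, $V$ extends to $\M\times\N$ with norm at most $2C\|V\|$.
\item[(iv)] Every bounded operator from $\A$ to a Banach space either is
weakly compact or is an isomorphism on a subspace isomorphic to $c_0$.
\end{itemize}
\end{theorem}

We first prove that analytic algebras have majorants, and then deduce the
four assertions. The starting point is a change of density.

\begin{lemma}\label{weight}
Let $\A$ be a finite subdiagonal algebra, and let $d\in\M$ be positive and
invertible with $\tau(d)=1$. There is a positive invertible $v\in\M$ such
that $v\leq2d^{-1/2}$, $\tau(v^{-2})\leq4$, and
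\[
\|v^{1/4}\cR g\|_{8/3}^2\leq2c^2\|v^{1/4}g\|_{8/3}^2\qquad(g\in\M).
\]
\end{lemma}

\begin{proof}
Applying (F3) to a row matrix over $\M$, with the subdiagonal algebra
$M_m(\A)$, we have
\[
\Big\|\sum(\cR g_i)(\cR g_i)^*\Big\|_2\leq c^2\Big\|\sum g_ig_i^*\Big\|_2
\qquad(g_1,\dots,g_m\in\M).
\]
Let $Q$ be the positive part of the unit ball of $L^2(\M,\tau)$, with the
weak topology. For $w_n\in Q$, it follows that
\[
\sum\|w_n^{1/2}\cR g_i\|_2^2\leq c^2\max_{w'\in Q}\sum\tau(w'g_ig_i^*).
\]
By minimax, there is $w_{n+1}\in Q$ with
$\|w_n^{1/2}\cR g\|_2^2\leq c^2\|w_{n+1}^{1/2}g\|_2^2$ for all $g\in\M$.
Start with $w_0=d^{1/2}$ and set $w=\sum_{n\geq0}2^{-n}w_n$. Then
$w\geq d^{1/2}$, $\|w\|_2\leq2$, and
\[
\|w^{1/2}\cR g\|_2\leq\sqrt2\,c\,\|w^{1/2}g\|_2\qquad(g\in\M).
\]
The inverse of $w$ is bounded. For $y\in L^2(\M,\tau)$ and $x\in\M$,
self-adjointness of $\cR$ gives
\[
|\langle w^{-1/2}\cR y,x\rangle|
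=|\langle w^{-1/2}y,w^{1/2}\cR(w^{-1/2}x)\rangle|
\leq\sqrt2\,c\,\|w^{-1/2}y\|_2\|x\|_2.
\]
Hence $\|w^{-1/2}\cR y\|_2\leq\sqrt2\,c\,\|w^{-1/2}y\|_2$.

Put $v=w^{-1}+\|d\|^{-1/2}1$. This is an invertible element of $\M$ with
$v\leq2d^{-1/2}$ and $\tau(v^{-2})\leq\tau(w^2)\leq4$. Since $\cR$ is
contractive on $L^2$, we also have
$\|v^{1/2}\cR y\|_2\leq\sqrt2\,c\,\|v^{1/2}y\|_2$. Consider the analytic
family of maps $y\mapsto v^{z/2}\cR(v^{-z/2}y)$. It is bounded by $c$ on
$L^4$ when $\re z=0$, and by $\sqrt2\,c$ on $L^2$ when $\re z=1$. Stein's
interpolation theorem at $z=1/2$ gives the assertion.
\end{proof}

\begin{proposition}\label{finite}
Every finite subdiagonal algebra has $K$-majorants, with $K=32c^2$.
\end{proposition}

\begin{proof}
Fix $h:\Omega\to\M$ with $0\leq h\leq1$, and let $\theta=K\|\E h\|^{1/4}$.
Write $L^1_{sa}$ for the self-adjoint part of $L^1(\M,\tau)$. Consider the
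ordered real Banach space
\[
Z=(L^1_{sa})^\Omega\times(L^1_{sa})^\Omega\times(L^1_{sa})^\Omega
\times L^1_{sa},
\]
the point $z_0=(h,0,0,-\theta1)$, and the real-linear map
$L:\A^\Omega\to Z$ given by
\[
L\alpha=(\re\alpha,\ K\re\alpha+\im\alpha,\ K\re\alpha-\im\alpha,\
-\E\re\alpha).
\]
Conditions (M1)--(M3) say exactly that $L\alpha\geq z_0$.

\smallskip
\noindent\emph{Step 1: It suffices to show that $z_0$ lies in the closure
of $L(\A^\Omega)-Z_+$.}

Suppose that $L\alpha_n\geq z_0-e_n$, where $\|e_n\|_Z\to0$. Fix $\omega$
and put $r=K\theta/\mathbb P(\omega)$. Each of the four operators
$\pm\re\alpha_n(\omega)$, $\pm\im\alpha_n(\omega)$ is bounded above by $r1$
plus a term tending to $0$ in $L^1$. Now $x\leq r1+e$ implies
$\|(x-r1)_+\|_1\leq\|e\|_1$. Therefore the $L^1$-distance from
$\alpha_n(\omega)$ to the ball of radius $2r$ in $\M$ tends to $0$. That
ball is weakly compact in $L^1$, so $(\alpha_n)$ has a weak cluster point
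$\alpha\in\M^\Omega$. It satisfies $L\alpha\geq z_0$, and it belongs to
$\A^\Omega$ by (F1).

\smallskip
\noindent\emph{Step 2: Separation.}

Assume that $z_0$ is not in that closure. By the Hahn--Banach theorem, there
is a positive functional on $Z$ which vanishes on the range of $L$ and is
strictly positive at $z_0$. It is given by positive random elements
$k,s_+,s_-$ of $\M$ and a positive element $d\in\M$. Put $s=s_++s_-$ and
\[
f=k+Ks-d-i(s_+-s_-).
\]
Vanishing on the range of $L$ means that $\re\tau(f(\omega)a)=0$ for all
$\omega\in\Omega$ and $a\in\A$. Thus $\tau(f(\omega)a)=0$ for all $a\in\A$.
By (F1), $f(\omega)\in\A$, and testing on $\D$ gives $f(\omega)\in\A_0$.

Positivity at $z_0$ means that $\E\tau(hk)>\theta\tau(d)$. Adding the same
small positive scalar to $k$ and $d$ preserves this inequality and does not
change $f$. After rescaling, we may therefore assume that $d$ is invertible,
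$\tau(d)=1$, and
\begin{equation}\label{separation}
\E\tau(hk)>\theta.
\end{equation}

Take $v$ from Lemma~\ref{weight}; note that it does not depend on $\omega$.
Define
\[
N(x)=\|v^{1/4}xv^{1/4}\|_{4/3}\qquad(x\in\M).
\]
This norm is increasing on the positive cone, and
$N(gg^*)=\|v^{1/4}g\|_{8/3}^2$. Operator monotonicity of the square root
gives $v^{1/2}\leq\sqrt2\,d^{-1/4}$, whence
\begin{equation}\label{Nd}
N(d)=\|d^{1/2}v^{1/2}d^{1/2}\|_{4/3}\leq\sqrt2\,\|d^{3/4}\|_{4/3}=\sqrt2.
\end{equation}

\smallskip
\noindent\emph{Step 3: For every $\omega$, we have $N(k)\leq16\sqrt2\,c^2$.}

Fix $\omega$ and put $U=k+Ks+d+s$. This is a positive invertible element of
$\M$. The operator $f$ is obtained by multiplying the positive summands
$k+Ks$, $d$, $s_+$, $s_-$ of $U$ by scalars of modulus one. Hence
\[
\begin{pmatrix}U&f\\ f^*&U\end{pmatrix}\geq0,
\qquad\text{and so}\qquad fU^{-1}f^*\leq U.
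\]
By (F2), write $U=b^*b$ with $b,b^{-1}\in\A$. Then $a=fb^{-1}$ belongs to
$\A_0$, and $aa^*\leq U$. The element $g=b^*-a$ satisfies $\cR g=b^*$ and
\[
gg^*=U+aa^*-2\re f\leq2U-2\re f=4d+2s\leq4d+\frac2KU.
\]
By Lemma~\ref{weight} and \eqref{Nd},
\[
N(U)=\|v^{1/4}\cR g\|_{8/3}^2\leq2c^2N(gg^*)
\leq8\sqrt2\,c^2+\frac{4c^2}{K}N(U).
\]
Since $4c^2/K\leq1/2$ and $0\leq k\leq U$, the claim follows.

\smallskip
\noindent\emph{Step 4: The contradiction.}

For $y\geq0$, the inequality $h\leq1$ gives
$(h^{1/2}yh^{1/2})^2\leq h^{1/2}y^2h^{1/2}$. Using this twice,
\begin{align*}
\|v^{-1/4}hv^{-1/4}\|_4^4&=\tau\big((h^{1/2}v^{-1/2}h^{1/2})^4\big)\\
&\leq\tau\big((h^{1/2}v^{-1}h^{1/2})^2\big)\leq\tau(hv^{-2}).
\end{align*}
Thus $\tau(hk)\leq N(k)\,\tau(hv^{-2})^{1/4}$ by H\"older's inequality.
From Step~3 and Jensen's inequality, we obtain
\[
\E\tau(hk)\leq16\sqrt2\,c^2\,\tau\big((\E h)v^{-2}\big)^{1/4}
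\leq32c^2\|\E h\|^{1/4}=\theta.
\]
This contradicts \eqref{separation}.
\end{proof}

\begin{proposition}\label{general}
Every analytic algebra has $K$-majorants, with $K=32c^2$.
\end{proposition}

\begin{proof}
We treat the cases of Definition~\ref{analytic} in order.

(a) The projections $e\in\D$ of finite trace increase to $1$. For $e\neq0$,
the algebra $e\A e$ is finite subdiagonal in $e\M e$. Apply
Proposition~\ref{finite} and Lemma~\ref{permanence}(ii).

(b) Choose a faithful normal state $\varphi$ with
$\varphi\circ\cE=\varphi$. By a theorem of Ji, Ohwada and Saito \cite{JOS},
the maximal subdiagonal algebra $\A$ is invariant under the modular group
$\sigma^\varphi$. Let $\widehat\M=\M\rtimes_{\sigma^\varphi}\mathbb R$, with
implementing unitaries $\lambda_t$. The formula
$\widehat\cE(x\lambda_t)=\cE(x)\lambda_t$ defines a faithful normal
conditional expectation onto $\widehat\D=\D\rtimes\mathbb R$. It preserves
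the canonical trace, which is semi-finite on $\widehat\D$ (see
\cite[Section~4]{HJX}).

Let $\widehat\A$ be the weak$^*$ closed span of the elements $a\lambda_t$,
$a\in\A$, $t\in\mathbb R$. It is an algebra on which $\widehat\cE$ is
multiplicative, and $\widehat\A+\widehat\A^\sharp$ is weak$^*$ dense.
Multiplicativity and faithfulness give
$\widehat\A\cap\widehat\A^\sharp=\widehat\D$. Hence $\widehat\A$ has
$K$-majorants by (a). It is invariant under the dual action, whose fixed
point algebra is $\M$. By Lemma~\ref{permanence}(iii), $\widehat\A\cap\M$
has $K$-majorants in $\M$. This algebra contains $\A$ and is subdiagonal
with respect to $\cE$, so it equals $\A$.

(c) By Lemma~\ref{permanence}(i), we may assume that $\mathcal P$ is finite.
The $\sigma$-finite projections commuting with $\mathcal P$ increase to $1$,
so by Lemma~\ref{permanence}(ii) we may assume that $\M$ is $\sigma$-finite.
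Now $\A$ consists of the block upper triangular elements, and it is
subdiagonal for the block diagonal expectation. It is also maximal. Indeed,
a strictly lower block $y$ of an element in a larger subdiagonal algebra
would satisfy $\cE(y^*y)=\cE(y^*)\cE(y)=0$. Thus (b) applies.

(d) In $\M\rtimes_\sigma\mathbb R$, the flow extends to the inner flow
$\operatorname{Ad}\lambda_t$. The analytic elements of an inner flow form
the nest subalgebra determined by the spectral projections of its generator
\cite{LM}. Hence $H^\infty(\operatorname{Ad}\lambda)$ has $K$-majorants by
(c). The dual action commutes with $\operatorname{Ad}\lambda_t$, and
$H^\infty(\operatorname{Ad}\lambda)\cap\M=H^\infty(\sigma)$. We conclude by
Lemma~\ref{permanence}(iii).
\end{proof}

Propositions~\ref{disjoint} and~\ref{truncation} now apply to every analytic
algebra, with absolute constants. The passage from truncation to a
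Khintchine inequality is the same as in the self-adjoint case \cite{HM1}.

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Write $\Phi=\sum\eps_i\phi_i$. For every random element $z$ of $\A$,
\eqref{bessel} gives
\[
|\E\,\Phi(z)|=\Big|\sum\phi_i(\E\,\eps_iz)\Big|\leq[\phi]\,\rc z.
\]
Taking the supremum over random contractions proves $\E\|\Phi\|\leq[\phi]$.

Fix an absolute integer $n$ for which the error in
Proposition~\ref{truncation} is at most $1/2$. If $x_i\in\A$ and
$\|(x_i)\|_{RC}\leq1$, then
\[
\Big|\sum\phi_i(x_i)\Big|=|\E\,\Phi(F_n)+\E\,\Phi(G-F_n)|
\leq2\sqrt n\,\E\|\Phi\|+\tfrac12[\phi].
\]
As $[\phi]$ is finite, $[\phi]\leq4\sqrt n\,\E\|\Phi\|$. Finally,
$\|(x_i)\|_{RC}^2\leq\sum\|x_i\|^2$ implies
$\sum\|\phi_i\|^2\leq[\phi]^2$, which gives cotype $2$.
\end{proof}

The next lemma is what makes approximation properties unnecessary. Its proof
adapts an extremal argument of Pisier \cite{P2}.

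\begin{lemma}\label{small}
Let $u:\A\to Y$ be bounded, where $Y$ has cotype $2$. For every random
contraction $z$ in $\A$,
\[
\big(\E\|uz\|^2\big)^{1/2}\leq C\,C_2(Y)\|u\|\,\rc z^{1/16}.
\]
\end{lemma}

\begin{proof}
Call a finite sequence $(x_j)$ in $\A$ \emph{admissible} if
$\|\sum\pm x_j\|\leq1$ for all choices of signs. Let $\pi$ be the supremum
of $(\sum\|ux_j\|^2)^{1/2}$ over admissible sequences. Then
$\pi\leq C_2(Y)\|u\|$.

Take $\Psi$ from Proposition~\ref{disjoint}. Put $\delta=\rc{1-\Psi}$, and
define $T:\A\to\A$ by $Tx=\E\,\Psi x\Psi$. Since
\[
x-Tx=\E(1-\Psi)x+\E\,\Psi x(1-\Psi),
\]
we have $\|I-T\|\leq2\delta$. For admissible $(x_j)$, it follows that
\[
\Big(\sum\|uTx_j\|^2\Big)^{1/2}
\geq\Big(\sum\|ux_j\|^2\Big)^{1/2}-2\delta\pi.
\]
On the other hand, \eqref{disj} shows that, for every $\omega$, the elements
$\Psi x_j\Psi$ together with $z/3$ form an admissible sequence. By
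convexity,
\[
\tfrac19\E\|uz\|^2+\sum\|uTx_j\|^2
\leq\E\Big(\tfrac19\|uz\|^2+\sum\|u(\Psi x_j\Psi)\|^2\Big)\leq\pi^2.
\]
Taking the supremum over $(x_j)$, we get
\[
\tfrac19\E\|uz\|^2\leq\pi^2\big(1-(1-2\delta)_+^2\big)\leq4\delta\pi^2.
\]
The lemma follows, because $\delta\leq C\rc z^{1/8}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii) and (iii)]
Let $G$ and $F_n$ be as in Proposition~\ref{truncation}. The elements
$z_n=(F_{n+1}-F_n)/(4\sqrt{n+1})$ are random contractions in $\A$, with
$\rc{z_n}\leq Ce^{-n/64}$. Moreover,
\[
G=F_1+\sum_{n\geq1}4\sqrt{n+1}\,z_n,
\]
and only finitely many terms are non-zero. By Lemma~\ref{small},
\[
\big(\E\|uG\|^2\big)^{1/2}
\leq2\|u\|+C\,C_2(Y)\|u\|\sum_{n\geq1}\sqrt{n+1}\,e^{-n/1024}.
\]
Using cotype $2$ once more, we obtain, for all finite sequences in $\A$,
\[
\sum\|ux_i\|^2\leq C\,C_2(Y)^4\|u\|^2
\Big(\Big\|\sum x_ix_i^*\Big\|+\Big\|\sum x_i^*x_i\Big\|\Big).
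\]
Minimax on pairs of states gives $f_1$ and $f_2$ as in (ii).

Let $H$ be the Hilbert space obtained from $\M$ with the seminorm
$(f_1(xx^*)+f_2(x^*x))^{1/2}$. The canonical map $j:\M\to H$ has norm at
most $\sqrt2$. We have $u=u_1j$ on $\A$, where $u_1$ is bounded on the
closure of $j(\A)$. Extend $u_1$ by zero on the orthogonal complement. Then
$u_1j$ extends $u$ to $\M$, and (ii) is proved.

For (iii), regard $V$ as an operator $u:\A\to\B^*$. By (i) and (ii),
$u=u_1j$ on $\A$, with $\|u_1\|\leq C\|V\|$. Let $u_2:\B\to H^*$ be the
restriction of the adjoint of $u_1$, so that $V(x,y)=(u_2y)(jx)$. Applying
(ii) to $u_2$ gives both the inequality and the extension.
\end{proof}

Assertion (iv) comes from the following alternative. For $C^*$-algebras, it
is contained in the theorems of Jarchow \cite{J} and Pfitzner \cite{Pf};
compare also the proof in \cite{FP}.

\begin{proposition}\label{alternative}
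Let $\A$ be an analytic algebra, $Y$ a Banach space, and $u:\A\to Y$ a
bounded operator. At least one of the following holds.
\begin{itemize}
\item[(a)] For every $\delta>0$, there is a positive functional $f$ on $\M$
such that $\|ux\|\leq f(x^*x+xx^*)^{1/2}+\delta\|x\|$ for all $x\in\A$.
\item[(b)] There are $w_n\in\A$ with $\inf_n\|uw_n\|>0$ and
$\|\sum\lambda_nw_n\|\leq3\max|\lambda_n|$ for all finite scalar sequences.
\end{itemize}
\end{proposition}

\begin{proof}
Assume that $\|u\|\leq1$ and that (a) fails for some $\delta>0$. Let $I$ be
the directed set of all positive functionals on $\M$. For each $f\in I$,
there is $z_f\in\A$ with
\[
\|z_f\|=1,\qquad \|uz_f\|>\delta,\qquad f(z_f^*z_f+z_fz_f^*)\leq1.
\]
The net $z_f^*z_f+z_fz_f^*$ tends to $0$ in the weak topology of the Banach
space $\M$.

Compose $u$ with a functional norming $uz_f$, and extend the result to $\M$
by the Hahn--Banach theorem. In the universal representation of the
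$C^*$-algebra $\M$, we obtain vectors $\xi_f,\eta_f$ of norm at most one
such that
\[
|\langle x\xi_f,\eta_f\rangle|\leq\|ux\|\quad(x\in\A),\qquad
|\langle z_f\xi_f,\eta_f\rangle|>\delta.
\]
Fix an ultrafilter $\mathcal U$ on $I$ containing all tails, and define
positive functionals of norm at most one by
\[
\psi(x)=\lim_{\mathcal U}\langle x\xi_f,\xi_f\rangle,\qquad
\psi'(x)=\lim_{\mathcal U}\langle x\eta_f,\eta_f\rangle.
\]

We construct sets $I=I_1\supset I_2\supset\cdots$ in $\mathcal U$, indices
$f_n\in I_n$ and contractions $\Psi_n\in\A$ such that \eqref{disj} holds for
the pair $\Psi_n,z_{f_n}$, and
\begin{equation}\label{later}
\|(1-\Psi_n)\xi_f\|+\|(1-\Psi_n^*)\eta_f\|<2^{-n-1}\delta
\qquad(f\in I_{n+1}).
\end{equation}
Suppose that $I_n$ is given. It is cofinal in $I$. By Mazur's theorem, there
are finitely supported probabilities on $I_n$ for which the random element
$z:f\mapsto z_f$ has $\rc z$ as small as we wish. The random contraction
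$\Psi$ of Proposition~\ref{disjoint} satisfies
\[
\E\big(\psi(|1-\Psi|^2)^{1/2}+\psi'(|1-\Psi^*|^2)^{1/2}\big)
\leq2\rc{1-\Psi}\leq C\rc z^{1/8}.
\]
We can therefore choose $f_n\in I_n$ so that $\Psi_n=\Psi(f_n)$ makes the
expression under the mean less than $2^{-n-1}\delta$. The set $I_{n+1}$ of
all $f\in I_n$ satisfying \eqref{later} then belongs to $\mathcal U$. This
completes the construction.

Put $w_n=\Psi_1\cdots\Psi_{n-1}z_{f_n}\Psi_{n-1}\cdots\Psi_1$. If
$|\lambda_n|\leq1$ for $n\leq m$, then
\[
\tfrac13\sum_{n\leq m}\lambda_nw_n
=\tfrac13\lambda_1z_{f_1}
+\Psi_1\big(\tfrac13\lambda_2z_{f_2}+\Psi_2(\cdots)\Psi_2\big)\Psi_1.
\]
Repeated use of \eqref{disj}, starting from the innermost term, shows that
this is a contraction. For contractions, we also have
$\|\xi-\Psi_{n-1}\cdots\Psi_1\xi\|\leq\sum_{k<n}\|\xi-\Psi_k\xi\|$, and
likewise for the $\Psi_k^*$. Since $f_n\in I_{k+1}$ for $k<n$,
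\eqref{later} gives
\[
\|uw_n\|\geq|\langle w_n\xi_{f_n},\eta_{f_n}\rangle|
\geq\delta-\sum_{k<n}2^{-k-1}\delta\geq\delta/2.
\]
Thus (b) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(iv)]
In case (b), the series $\sum w_n$ is weakly unconditionally Cauchy and
$(uw_n)$ is bounded away from zero. By the Bessaga--Pe\l czy\'nski theorem
\cite[Chapter~V]{D}, $u$ is an isomorphism on a copy of $c_0$.

In case (a), the Hahn--Banach theorem shows that, for every $\delta>0$,
\begin{equation}\label{hull}
u^*(B_{Y^*})\subset E_\delta+\delta B_{\A^*},
\end{equation}
where $B_X$ denotes the closed unit ball of $X$, and $E_\delta$ is the image
of a Hilbert space ball under a bounded operator. By Grothendieck's
criterion \cite[Chapter~XIII]{D}, $u^*(B_{Y^*})$ is relatively weakly
compact. Hence $u$ is weakly compact, and the proof of Theorem~\ref{main} is
finished.
\end{proof}

We turn to consequences. For a semi-finite subdiagonal algebra, let
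$H^1_0\subset L^1(\M,\tau)$ be the preannihilator of $\A$, and let
$H^1=H^1_0+L^1(\D,\tau)$. These are the usual Hardy spaces.

\begin{corollary}\label{quotient}
The spaces $L^1(\M,\tau)/H^1_0$ and $L^1(\M,\tau)/H^1$ have cotype $2$, with
an absolute constant. For $y_1,\dots,y_n\in L^1(\M,\tau)$, the average
$\E\operatorname{dist}(\sum\eps_iy_i,H^1_0)$ is equivalent, with absolute
constants, to
\[
\inf\Big\{\Big\|\Big(\sum a_i^*a_i\Big)^{1/2}\Big\|_1
+\Big\|\Big(\sum b_ib_i^*\Big)^{1/2}\Big\|_1:
a_i+b_i-y_i\in H^1_0\Big\}.
\]
\end{corollary}

\begin{proof}
The space $L^1/H^1_0$ is the predual of $\A$, so it embeds isometrically in
$\A^*$. The displayed infimum is a quotient norm whose dual is
$\|\cdot\|_{RC}$ on $\A^n$. It therefore equals the quantity $[\,\cdot\,]$
of Theorem~\ref{main}(i). Finally,
\[
\operatorname{dist}(y,H^1)\leq\operatorname{dist}(y-\cE y,H^1_0)
\leq2\operatorname{dist}(y,H^1),
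\]
so $L^1/H^1$ embeds in $L^1/H^1_0$.
\end{proof}

For $\M=B(\ell^2)$, this says that the quotient of the trace class by its
upper triangular part has cotype $2$. The next result includes a counterpart
for $L^1/H^1$ of the dichotomy for subspaces of $L^1(\M,\tau)$ discussed in
\cite{R2}.

\begin{corollary}
Let $\A$ be an analytic algebra.
\begin{itemize}
\item[(i)] $\A^*$ is weakly sequentially complete, and $\A$ is a
Grothendieck space: weak$^*$ convergent sequences in $\A^*$ converge weakly.
\item[(ii)] Every closed subspace $X$ of $\A^*$ either is superreflexive or
contains a copy of $\ell^1$ which is complemented in $\A^*$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) The dual of a space with property (V) is weakly sequentially complete
\cite{Pe}. An operator $\A\to c_0$ which is not weakly compact would fix a
copy of $c_0$. By Sobczyk's theorem, that copy would be complemented in
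$\A$. This is impossible in a dual space.

(ii) Define $u:\A\to X^*$ by $(ux)(\phi)=\phi(x)$, and apply
Proposition~\ref{alternative}. In case (a), \eqref{hull} gives
$B_X\subset E_\delta+\delta B_{\A^*}$ for every $\delta>0$. These inclusions
pass to ultrapowers, and ultrapowers of Hilbert spaces are Hilbert spaces.
Hence every ultrapower of $X$ is reflexive.

In case (b), the map $S:\phi\mapsto(\phi(w_n))_n$ is bounded from $\A^*$ to
$\ell^1$. It is not compact on $X$, since $\inf\|uw_n\|>0$. By taking
differences and a subsequence, we find a bounded sequence $(\phi_k)$ in $X$
such that $(S\phi_k)$ is a small perturbation of a seminormalized block
sequence. Thus $(S\phi_k)$ is equivalent to the basis of $\ell^1$ and has
complemented span. Composing $S$ with a projection onto that span and with
the map $S\phi_k\mapsto\phi_k$ gives the required projection.
\end{proof}

We also obtain the analogue of the operator space Grothendieck theorem of
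Pisier--Shlyakhtenko \cite{PS} and Haagerup--Musat \cite{HM2}. For a
bilinear form $V$, let $\|V\|_{jcb}$ be the supremum of the norms of the maps
\[
M_m(\A)\times M_m(\B)\to M_m\otimes M_m,\qquad
(a\otimes x,b\otimes y)\mapsto V(x,y)\,a\otimes b.
\]

\begin{corollary}
Let $\A\subset\M$ and $\B\subset\N$ be analytic algebras, and let $V$ be a
bilinear form on $\A\times\B$ with $\|V\|_{jcb}\leq1$. There are states
$f_1,f_2$ on $\M$ and $g_1,g_2$ on $\N$ such that
\[
|V(x,y)|\leq C\big(f_1(xx^*)^{1/2}g_1(y^*y)^{1/2}
+f_2(x^*x)^{1/2}g_2(yy^*)^{1/2}\big),
\]
where $C$ is an absolute constant.
\end{corollary}

\begin{proof}
We use the reduction of Regev and Vidick \cite{RV}. For $t>0$ and
$i,j\leq m$, let $L_{ij}(t)$ be the length of
$[i-1,i]\cap[(j-1)t^2,jt^2]$. The row sums of this matrix are at most $1$,
its column sums are at most $t^2$, and
\[
\sum_{i,j\leq m}\frac{L_{ij}(t)}{\sqrt{ij}}
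=\int_0^{m\min(1,t^2)}\frac{ds}{\sqrt{\lceil s\rceil\lceil s/t^2\rceil}}
=t\log m+O(1)\qquad(m\to\infty).
\]
Compose the $m$-th amplification of $V$ with the vector state obtained by
normalizing $\sum_{i\leq m}i^{-1/2}e_i\otimes e_i$. This gives a form of
norm at most one on $M_m(\A)\times M_m(\B)$. Given finitely many
$x_k\in\A$, $y_k\in\B$ and $t_k>0$, apply Theorem~\ref{main}(iii) to the
pairs
\[
L_{ij}(t_k)^{1/2}e_{ij}\otimes x_k,\qquad
t_k^{-1}L_{ij}(t_k)^{1/2}e_{ij}\otimes y_k.
\]
Summing over $i,j,k$ and letting $m\to\infty$, we obtain
\begin{multline*}
\sum|V(x_k,y_k)|\leq C\Big(\Big\|\sum x_kx_k^*\Big\|
+\Big\|\sum y_k^*y_k\Big\|\\
+\Big\|\sum t_k^2x_k^*x_k\Big\|+\Big\|\sum t_k^{-2}y_ky_k^*\Big\|\Big).
\end{multline*}
By minimax, there are states such that, for all $x$, $y$ and $t>0$,
\[
|V(x,y)|\leq C\big(f_1(xx^*)+g_1(y^*y)+t^2f_2(x^*x)+t^{-2}g_2(yy^*)\big).
\]
Replace $(x,y)$ by $(rx,y/r)$ and minimize independently in $r$ and $rt$.
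\end{proof}

In the commutative case, Bourgain \cite{B1} also proved that reflexive
subspaces of $L^1/H^1$ lift linearly to $L^1$. Our extension argument in
Theorem~\ref{main}(ii) uses an orthogonal projection, and it does not give
this stronger conclusion.

\medskip
\noindent\textbf{Problem:}
\emph{Let $\A\subset\M$ be an analytic algebra and $X$ a reflexive subspace
of $\A^*$. Does the restriction map $\M^*\to\A^*$ have a bounded linear
right inverse on $X$?}

\end{document}
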